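# Computing the Riemann zeta function in time $t^{3/10}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute $\zeta(\frac12+it)$ to within $t^{-\lambda}$, for any fixed $\lambda$, in time $t^{3/10}(\log t)^{O(1)}$. The best previous exponent was Hiary's $4/13$. The same idea computes $\sum_{n\le N}d(n)$ and the number of lattice points in a circle of radius $\sqrt N$ exactly in time $N^{3/10}(\log N)^{O(1)}$. It also lowers the exponent for $L$-functions of holomorphic cusp forms from $7/8$ to $2/3$. All the algorithms are deterministic.

## 1. Results

Write $e(x)=e^{2\pi ix}$. Time means bit operations on a random-access machine.

### The zeta function

The Riemann–Siegel formula computes $\zeta(\frac12+it)$ to within $t^{-\lambda}$ in time $t^{1/2+o(1)}$. Schönhage [Sc] lowered the exponent to $3/8$, and Heath-Brown to $1/3$ (see [H1]). Hiary [H2] showed that a truncated theta sum $\sum_{k\le n}e(zk+\tau k^2)$, with $z,\tau$ real, can be computed to within $\varepsilon$ in time $\log(n/\varepsilon)^{O(1)}$. Kuznetsov [K] simplified that algorithm, which also yields the exponent $1/3$.

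Using cubic sums, Hiary [H1] reached $4/13=0.3076\ldots$. To my knowledge this has remained the best proved exponent. Lewis and Brereton [LB] report operation counts with exponents between $0.25$ and $0.3$, but these are for $10^{23}\le t\le10^{35}$ and grow as a power of the reciprocal of the error.

**Theorem 1.** *Let $T\ge10$ and let $P\ge\log T$ be an integer. In time $T^{3/10}P^{O(1)}$ one can build a table from which $\zeta(\sigma+it)$ can be computed to within $e^{-P}$ in time $P^{O(1)}$, for any $\frac12\le\sigma\le2$ and $T\le t\le T+T^{3/10}$.*

In particular, one value costs $t^{3/10}(\log t)^{O(1)}$ at accuracy $t^{-\lambda}$, including all precomputation. Theorem 1 follows from a cubic analogue of the theta algorithm.

**Theorem 2.** *Let $V\ge1$ and let $P\ge\log(3V)$ be an integer. In time $V^3P^{O(1)}$ one can build a table with the following property. Given integers $1\le K\le e^P$ and $0\le j\le P$, and a real polynomial $f$ of degree at most $3$ with $|f'''|K^3\le V$, the sum*
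$$\sum_{0\le k<K}(k/K)^j\,e(f(k))$$
*can be computed to within $e^{-P}$ in time $P^{O(1)}$.*

The corresponding result [H1, Theorem 2.2] has $V^4$ in place of $V^3$ and requires $V\le K$.

### The divisor and circle problems

Polymath [Po] and Sladkey [Sl] computed $\sum_{n\le N}d(n)$ in time $N^{1/3+o(1)}$ by polygonal approximation, a method that also applies to the circle. Li [Li] recently gave a randomized algorithm for the divisor sum with expected time $N^{9/28+o(1)}$, where $9/28=0.3214\ldots$.

**Theorem 3.** *For an integer $N\ge3$, the numbers $\sum_{n\le N}d(n)$ and $\#\{(m,n)\in\mathbb Z^2:m^2+n^2\le N\}$ can be computed exactly and deterministically in time $N^{3/10}(\log N)^{O(1)}$.*

### Cusp forms

Fix a holomorphic cusp form $F(z)=\sum_{n\ge1}a_ne(nz)$ of integral weight $k$ for a subgroup of finite index in $SL_2(\mathbb Z)$. Put $L(F,s)=\sum a_nn^{-s-(k-1)/2}$. We regard $F$ as given in the following sense: for each of the finitely many forms $F|_k\gamma$ with $\gamma\in SL_2(\mathbb Z)$, the $n$th Fourier coefficient can be computed to $b$ bits in time $(nb)^{O(1)}$. Ramanujan's $\Delta$ is an example.

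For congruence subgroups, Vishe [Vi] computed $L(F,\frac12+it)$ in time $t^{7/8+\varepsilon}$. His result also covers Maass forms, which we do not treat.

**Theorem 4.** *For $t\ge10$ and an integer $P\ge\log t$, the values $L(F,\frac12\pm it)$ can be computed to within $e^{-P}$ in time $O_F(t^{2/3}P^{O(1)})$.*

### The method

Cutting a sum into blocks and reading each block from a table built by the fast Fourier transform (FFT) is Schönhage's idea. Reuse of tabulated blocks also underlies [H1], [Li] and [Vi]. The exponent depends on how many essentially different blocks there are.

We reduce this number by expanding each block about the *simplest rational slope that occurs in it*. For cubic sums this is the transformation of Bombieri and Iwaniec [BI]; see also [Hu] and [H3]. It leaves four rapidly varying parameters. The main point is that these range over only $O(V^3)$ distinguishable values, uniformly in the denominator of the slope. Gaussian weights make the transformation exact, so no stationary phase expansion is needed.

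For Theorem 3 the corresponding device is Voronoï's tangent polygon, used in [Sl]. For Theorem 4 it is a transformation in the style of Jutila [J].

### Conventions

We may assume that $P$ exceeds any fixed constant. Real inputs are given as rationals with $P^{O(1)}$ bits. A computation is *fast* if it takes time $P^{O(1)}$. A quantity is *negligible* if it is $O(e^{-c_0P^2})$ for a constant $c_0>0$. It remains negligible after multiplication by $e^{O(P)}$.

Our numerical steps are evaluations of standard functions, polynomial arithmetic, finite sums and FFTs, applied to numbers of size at most $\exp(P^{O(1)})$. A working precision of $P^{O(1)}$ bits makes rounding errors negligible, so we track only truncation errors.

If a function is holomorphic and bounded by $B$ on $|x|\le2$, its Taylor polynomial of degree $n$ has coefficients bounded by $B$ and error at most $2^{-n}B$ on $|x|\le1$. We use this repeatedly.

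Throughout, $g(x)=e^{-\pi x^2}$. Other notation is local to each section.

## 2. Two lemmas

**Lemma 5.** *Let $I$ be a closed interval of length $|I|>0$, and let $a/q\in I$ have the least possible denominator. Then there is an integer $\bar a$ with*
$$a\bar a\equiv1\pmod q,\qquad |\bar a|\le\frac{2}{q|I|}.$$

*Proof.* If $q=1$, take $\bar a=0$. Otherwise let $a_1/q_1<a/q<a_2/q_2$ be the neighbours of $a/q$ among fractions of denominator at most $q$. Then $q_1+q_2=q$ and $aq_1-a_1q=a_2q-aq_2=1$. Neither neighbour lies in $I$, so
$$|I|\le\frac1{q_1q_2}\le\frac2{q\min(q_1,q_2)}.$$
Both $q_1$ and $-q_2$ are inverses of $a$ modulo $q$. ∎

If $I$ has rational endpoints, continued fractions find $a$, $q$ and $\bar a$ in polynomial time.

**Lemma 6.** *Let $L$ be large, let $0\le k\le L$ and $1\le U\le L$ be integers, and let $p$ be a cubic polynomial with rational coefficients of at most $L$ bits. Then*
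$$\int_{-U}^Uu^kg(u)e(p(u))\,du$$
*can be computed to within $e^{-L}$ in time $L^{O(1)}$.*

*Proof.* Put $\Lambda=L^3$. Start with unit intervals. Repeatedly bisect any interval whose midpoint is within $20$ times its length of a complex zero of $p'$, and discard intervals shorter than $e^{-\Lambda}$. Only $O(1)$ intervals of each length are bisected. Hence $O(\Lambda)$ intervals remain, and the discarded ones contribute $O(L^Le^{-\Lambda})$.

Take a remaining interval with midpoint $u_0$ and length $\ell$, and put $\mu=p'(u_0)$. Factoring $p'$ shows that $|p'(u)/\mu-1|\le\frac14$ for $|u-u_0|\le2\ell$.

If $|\mu|\ell\le\Lambda$, keep the interval. Otherwise replace it by the other three sides of the rectangle swept out by translating it through $i\Lambda/\mu$. On this rectangle $\operatorname{Im}p(x+iy)\ge\frac34\mu y\ge0$. The far side therefore contributes $O((L+2)^Le^{-\Lambda})$, and we drop it.

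On each segment that is left, $-\pi u^2+2\pi ip(u)$ differs by $O(\Lambda)$ from its value at a real endpoint. Expand the exponential of this difference to $O(\Lambda)$ terms, with error at most $e^{-\Lambda}$, and integrate the resulting polynomial. ∎

## 3. Cubic sums: proof of Theorem 2

### 3.1. Reduction to Gaussian weights

It suffices to treat $j=0$. Indeed, for $0\le x\le1$ and $\delta=2^{-5P}$,
$$x^j=\left(\frac{e(\delta x)-1}{2\pi i\delta}\right)^j+O(j\delta).$$
Up to an error $O(e^{-2P})$, this expresses the weighted sum through $j+1$ unweighted sums with the same $f'''$ and with coefficients $e^{O(P^2)}$. We then apply the case $j=0$ with $P$ replaced by a large multiple of $P^2$.

By conjugation we may assume $f'''\ge0$, and we reduce the coefficients of degree at most $2$ modulo $1$. Choose a rational $\gamma\ge e^{-3P}$ with $|\gamma^3-f'''|\le e^{-8P}$. Changing the leading coefficient so that
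$$f'''=c:=\gamma^3$$
changes the sum by $O(e^{-4P})$, and now $cK^3\le2V$. Call $M$ a *scale* if $M=2^i/\gamma$ with $i\in\mathbb Z$. For a scale, $cM^3=8^i$.

Let $J=[-\frac12,K-\frac12]$, $g_A(x)=A^{-1}g(x/A)$ and $\chi_A=1_J*g_A$. If $d(y)$ is the distance from $y$ to the nearer endpoint of $J$, then
$$|\chi_A(y)-1_J(y)|\ll g(d(y)/A).\tag{1}$$

Suppose $A\ge M$. As a function of $y$, the product $g_A(y-u)g_M(x-y)$ is $g_{\sqrt{A^2+M^2}}(x-u)$ times a translate of $g_B$, where $B=AM/\sqrt{A^2+M^2}\ge M/\sqrt2$. Apply Poisson summation in $y$ and integrate over $u\in J$. This gives
$$\frac1P\sum_{y\in(M/P)\mathbb Z}\chi_A(y)\,g\Big(\frac{x-y}M\Big)=\big(1+O(e^{-P^2})\big)\chi_{\sqrt{A^2+M^2}}(x).\tag{2}$$
The choices $A=\sqrt3M$ and $A=\sqrt{15}M$ represent $\chi_{2M}$ and $\chi_{4M}$.

Let $M_0$ be the largest scale at most $1/P$, and $M_1$ the largest scale at most $K/2$. By (1), $1_J-\chi_{2M_0}$ has negligible norm in $\ell^1(\mathbb Z)$. Also
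$$\chi_{2M_0}=\chi_{2M_1}+\sum_{M_0\le M<M_1}(\chi_{2M}-\chi_{4M}),$$
where the sum runs over $O(P)$ scales.

Insert (2) in each term. By (1), in $\chi_{2M}-\chi_{4M}$ we need only the $O(P^2)$ points $y$ with $d(y)\le PM$. In $\chi_{2M_1}$ we need only the $O(P^2)$ points within $PM_1$ of $J$. The total error is negligible in $\ell^1(\mathbb Z)$. The coefficients are bounded and are given by values of the error function.

It therefore suffices to compute fast, with negligible error, the sums
$$S=\sum_{n\in\mathbb Z}g\Big(\frac{n-y}M\Big)e(f(n)),\qquad v:=cM^3=8^i\le V.\tag{3}$$
Here $y$ and $M$ are rational and of size $e^{O(P)}$. If $M<1$, we sum $O(P)$ terms directly. Assume from now on that $M\ge1$.

### 3.2. An exact transformation

Let $a/q$ be any reduced fraction, and let $a\bar a\equiv1\pmod q$. Define $x_*$ by $f''(x_*)=a/q$, and put
$$\theta=\frac{y-x_*}M,\qquad\rho=\frac Mq,\qquad\beta=-\frac{\bar a}{2q},\qquad D=1+v+v|\theta|,$$
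$$\mathcal A(\xi)=\int_{\mathbb R}g(u-\theta)\,e\Big(\frac{vu^3}6-\xi u\Big)du.$$

**Lemma 7.** *There are $C\in\mathbb C$, $\alpha\in[0,1)$ and $\eta\in\mathbb R$, with $|C|\le M$ and $|\eta|\le\rho/2$, such that*
$$S=C\sum_{h\in\mathbb Z}e(\alpha h+\beta h^2)\,\mathcal A(\rho h+\eta).\tag{4}$$
*They can be computed fast if $a,\bar a,q$ have $O(P)$ bits. Moreover,*
$$\mathcal A(\xi)\ll\exp\big(-\pi|\xi-v\theta^2/2|/D\big).\tag{5}$$

*Proof.* The function $\psi(n)=e\big(an(n+q)/(2q)\big)$ on $\mathbb Z$ has period $q$ and satisfies $\psi(n+m)=\psi(n)\psi(m)e(amn/q)$. Write $a\bar a=1+bq$. Taking $m=\bar ah$ and using $h^2\equiv h\pmod 2$, we find
$$G_h:=\frac1q\sum_{n\bmod q}\psi(n)e(hn/q)=G_0\,\overline{\psi(\bar ah)}=G_0\,e\Big(\beta h^2-\frac{(a+b)\bar ah}2\Big).$$
The Gauss sum $G_0$ is computed fast by the theta algorithm of [H2], [K].

By the choice of $x_*$, there are rationals $A_0,A_1$ with
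$$f(x)-\frac{ax(x+q)}{2q}=A_0+A_1(x-x_*)+\frac c6(x-x_*)^3.$$
Insert $\psi(n)=\sum_{h\bmod q}G_he(-hn/q)$ in (3), apply Poisson summation, and substitute $x=x_*+Mu$. The result is
$$S=M\sum_{h\in\mathbb Z}G_h\,e(A_0-hx_*/q)\,\mathcal A\big(\rho(h-qA_1)\big).$$
Shifting $h$ by an integer nearest to $qA_1$ gives (4).

For (5), put $u=\theta+w$ and $\xi'=\xi-v\theta^2/2$. Up to a factor of modulus one, the integrand is
$$g(w)\,e(vw^3/6+v\theta w^2/2-\xi'w).$$
Move the contour to $w=x-i\operatorname{sgn}(\xi')/(2D)$, $x\in\mathbb R$. The integrand has Gaussian decay throughout the strip. On the new line it is $O\big(\exp(-\pi x^2/2+\pi|x|-\pi|\xi'|/D)\big)$. ∎

If $D/\rho\le3$, then by (5) all but $O(P^2)$ terms of (4) together contribute a negligible amount. Each remaining term is computed fast by Lemma 6, after truncating to $|u-\theta|\le P$. So $S$ can be computed fast, without any table, whenever some fraction satisfies
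$$\frac D\rho=\frac qM+\frac{vq}M+M\,|qf''(y)-a|\le3.\tag{6}$$
The equality here follows from $v\theta=M^2(f''(y)-a/q)$.

### 3.3. Choice of the fraction

Let $a/q$ have the least denominator in
$$I=[f''(y)-cM,\ f''(y)+cM],\qquad |I|=2v/M^2.$$
For this fraction $|\theta|\le1$. There are three cases.

*Case 1: $v\le1$ or $q>M$.* Use continued fractions to find a reduced $a'/q'$ with $q'\le M$ and $|q'f''(y)-a'|\le1/M$. We claim that $vq'/M\le1$. This is clear if $v\le1$. If $q>M$, then $a'/q'\notin I$, so $cM<1/(q'M)$, which gives the claim. Thus $a'/q'$ satisfies (6).

*Case 2: $v>1$ and $q\le M/v$.* Then $D\le3v\le3\rho$, so $a/q$ satisfies (6).

*Case 3: $1\le\rho<v$.* Choose $\bar a$ by Lemma 5. Then
$$|\beta|\le\frac1{q^2|I|}=\frac{\rho^2}{2v}.\tag{7}$$
Only this case needs the table. When $\rho$ is small the sum (4) is long, but (7) confines $\beta$ to a correspondingly short interval.

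### 3.4. The table

Let $R$ be the power of two with $R\le\rho<2R$, and put $H=v/R$. Then $H$ is also a power of two. By (5), the $h$th term of (4) is $O(e^{-|h|/H})$. With negligible error we may therefore restrict to $|h|\le P^2H$, and to $|u|\le P$ in the integral $\mathcal A$.

Round $\alpha,\beta,\rho,\eta$ down to $\alpha_0,\beta_0,\rho_0,\eta_0$ on the following grids. The range of $\beta$ comes from (7).

| Parameter | Range | Grid | Number of values |
|---|---|---|---|
| $\alpha$ | $[0,1)$ | $H^{-1}\mathbb Z$ | $H$ |
| $\beta$ | $[-2v/H^2,\,2v/H^2]$ | $H^{-2}\mathbb Z$ | $4v+1$ |
| $\rho$ | $[R,2R)$ | $H^{-1}\mathbb Z$ | $v$ |
| $\eta$ | $[-R,R]$ | $\mathbb Z$ | $2R+1$ |

Since $HR=v$, there are $O(v^3)$ grid points, whatever the value of $R$.

Including the factor $e(\alpha h+\beta h^2)$, the integrand in (4) equals
$$g(u)\,e\Big(\alpha_0h+\beta_0h^2+\frac{vu^3}6-(\rho_0h+\eta_0)u\Big)\cdot g(\theta)\exp E(h/H,u),$$
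where
$$E(x,u)=2\pi\theta u+2\pi i(\delta_1x+\delta_2x^2-\delta_3xu-\delta_4u),\qquad0\le\delta_i<1.$$
For $|x|\le P^2$ and $|u|\le P$ we have $E\ll P^4$. So $\exp E$ may be replaced, with negligible error, by $O(P^4)$ terms of the exponential series. This is a polynomial in $x$ and $u$ whose coefficients can be computed fast.

Thus $S$ is, up to a negligible error, a fast computable linear combination of the numbers
$$W_{j,k}=\sum_{|h|\le P^2H}\Big(\frac hH\Big)^je(\alpha_0h+\beta_0h^2)\int_{-P}^Pu^kg(u)\,e\Big(\frac{vu^3}6-(\rho_0h+\eta_0)u\Big)du,$$
with $0\le j,k\ll P^4$. These depend only on $v$, $R$ and the grid point. We store them all.

To compute them, fix everything except $\alpha_0$. Evaluate the $O(P^2H)$ integrals by Lemma 6, with $L$ a sufficiently large fixed power of $P$. Collect the terms according to $h\bmod H$. One FFT of length $H$ then gives $W_{j,k}$ for all $H$ values of $\alpha_0$.

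The cost is $P^{O(1)}$ per entry. There are $O(P^2)$ pairs $(v,R)$, so the whole table takes time $V^3P^{O(1)}$. This proves Theorem 2. ∎

## 4. The zeta function: proof of Theorem 1

Let $X=2^{9P}$. For $s=\sigma+it$ in the stated range, Euler's summation formula gives
$$\zeta(s)=\sum_{n\le X}n^{-s}+\frac{X^{1-s}}{s-1}+O(|s|X^{-1/2}),$$
and the error is $O(e^{-2P})$. The length of this sum is harmless, because our cost will depend on $X$ only through $\log X$.

Let $Q$ be a power of two with $200\,T^{3/10}\le Q<400\,T^{3/10}$, and put $\Delta=2\pi/Q$. Split the integers in $[1,X]$ into consecutive, possibly empty, blocks $\mathcal B_b$, with $0\le b\ll PQ$, so that
$$\log n=\Delta(b+r_n),\qquad |r_n|\le1\qquad(n\in\mathcal B_b).$$

**Block moments.** We first compute
$$\mu_{b,j}=\sum_{n\in\mathcal B_b}r_n^{\,j}\,n^{-iT}\qquad(0\le j\ll P)$$
to within $e^{-CP}$, where $C$ is a large constant. Blocks with at most one element are immediate. Otherwise write the block as $n=n_0+k$, $0\le k<K$. Then $K/n_0\le2(e^{2\Delta}-1)\le32/Q$.

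Let $f(k)$ be the cubic Taylor polynomial at $k=0$ of $-\frac T{2\pi}\log(n_0+k)$. Then
$$|f'''|K^3\ll T/Q^3\le T^{1/10}.$$
For complex $|k|\le2K$, the Taylor remainder is $O(T/Q^4)=O(1)$. On the same disc $\Delta^{-1}\log(n_0+k)-b=O(1)$. Hence
$$r_n^{\,j}n^{-iT}=w(k/K)\,e(f(k)),$$
where $w$ is holomorphic and of size $e^{O(P)}$ on the disc of radius $2$.

Replace $w$ by a Taylor polynomial of degree $O(P)$. Then apply Theorem 2 with $V\asymp T^{1/10}$ and with $P$ replaced by a large multiple of itself. One table serves all the blocks, so the total time is
$$(V^3+Q)P^{O(1)}=T^{3/10}P^{O(1)}.$$

**Assembling the blocks.** This step follows the multiple-evaluation idea of [OS]. Write $s=iT+im+z$, where $0\le m<Q$ is an integer and $|z|\le3$. For $n\in\mathcal B_b$,
$$n^{-s}=n^{-iT}\,e(-mb/Q)\,\exp(-z\Delta b)\,\exp\big(-(im+z)\Delta r_n\big).$$
The last two exponents are $O(P)$ and $O(1)$. Expanding both exponentials to $O(P)$ terms gives
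$$\sum_{n\le X}n^{-s}=\sum_{j,l\ll P}\frac{(-z)^l\big(-(im+z)\Delta\big)^j}{l!\,j!}\sum_b(\Delta b)^l\mu_{b,j}\,e(-mb/Q)+O(e^{-2P}).$$
Errors in the moments are magnified by at most $e^{O(P)}$, which is acceptable if $C$ is large enough.

For each $(j,l)$, one FFT of length $Q$ gives the inner sum for every $m$. Once these sums are stored, each value of $\zeta(s)$ is obtained fast. ∎

## 5. Lattice points: proof of Theorem 3

In this section *fast* means time $(\log N)^{O(1)}$, and $\tilde O$ hides powers of $\log N$. All comparisons and roundings involve algebraic numbers of bounded degree and height $N^{O(1)}$, so they can be done fast and exactly.

Assume that $N$ is large, and put $Q=\lceil N^{3/10}\rceil$. Then
$$N^3/Q^9\le Q,\qquad N/Q^4\le1.\tag{8}$$

For the hyperbola put $\Psi(x,y)=xy$, $h(x)=N/x$ and $x_1=\sqrt N$. For the circle put $\Psi(x,y)=x^2+y^2$, $h(x)=\sqrt{N-x^2}$ and $x_1=\sqrt{N/2}$. In both cases the number of pairs of positive integers with $\Psi\le N$ is
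$$2\sum_{0<m\le x_1}\lfloor h(m)\rfloor-\lfloor x_1\rfloor^2.$$
It suffices to compute this sum.

We replace each short arc of the curve by a tabulated parabola, and then correct the count point by point. Call a lattice point *close* if $|\Psi-N|\le C_0Q$, where $C_0$ is a sufficiently large constant. Shiu's theorem [Sh] gives $\sum_{x-y<n\le x}d(n)\ll y\log x$ for $x^{1/4}\le y\le x$. An integer $n$ has at most $4d(n)$ representations as a sum of two squares. So in both cases there are $O(Q\log N)$ close points. This will bound the number of corrections.

### 5.1. The steep part of the hyperbola

We first treat $m\le\sqrt{N/Q}$ for the hyperbola. Sum the terms $m<Q$ directly. Put $V=N/Q^3$. For each power of two $K$ with $1\le K\le V^{1/2}$, cut $[KQ,2KQ)$ into $Q$ blocks of length $K$. Stop at $\sqrt{N/Q}$, and sum a final incomplete block directly.

On a block $m=m_0+i$, $0\le i<K$, we have
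$$\Big|\frac Nm-\Big(\frac N{m_0}-\frac{N}{m_0^2}i+\frac{N}{m_0^3}i^2\Big)\Big|\le\frac{N}{KQ^4}\le\frac1K.$$
Remove the integer parts of the first two coefficients, whose contribution is explicit. Round the three remaining coefficients down to multiples of $K^{-1}$, $K^{-2}$ and $K^{-3}$. Since $N/m_0^3\le V/K^3$, we obtain one of $O(K^3V)$ polynomials $p$. The total error is at most $4/K$.

For every such $p$, tabulate $\sum_i\lfloor p(i)\rfloor$ and the list of those $i$ for which $p(i)$ is within $4/K$ of an integer. This takes time $\tilde O(K^4V)$, and $K^4V\le V^3\le Q$.

Only listed indices can need correction, and we check each of them directly. For a listed index, $N/m$ is within $8/K$ of an integer $n$. Then $|mn-N|\le16Q$, so $(m,n)$ is close. The total time is $\tilde O(Q)$.

### 5.2. The tangent polygon

On the remaining range, $-h'$ runs over $[1,Q]$ for the hyperbola and over $[0,1]$ for the circle. Start from the unit intervals $[n,n+1]$ in this range. Split an interval $[a/q,a'/q']\subseteq[n,n+1]$ at its mediant as long as $qq'<Q/\max(n,1)$. For each $n$, a pair $(q,q')$ occurs at most once. We therefore obtain $O(Q\log^2Q)$ intervals, each with $a'q-aq'=1$.

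Parametrize the hyperbola by $\sqrt N(e^{-\phi},e^\phi)$ and the circle by $\sqrt N(\sin\phi,\cos\phi)$. Then $-h'$ is $e^{2\phi}$ or $\tan\phi$. Each interval corresponds to an arc whose $\phi$-length $\epsilon$ satisfies $N^{-O(1)}\le\epsilon\le1/Q$.

Fix an arc with endpoints $p_0,p_1$. Put $\chi=\cosh\epsilon$ for the hyperbola and $\chi=\cos\epsilon$ for the circle. The bilinear form of $\Psi$ satisfies $\langle p_i,p_i\rangle=N$ and $\langle p_0,p_1\rangle=N\chi$. So the tangents at the endpoints meet at $o=(p_0+p_1)/(1+\chi)$. In the coordinates $z=o+X(p_0-o)+Y(p_1-o)$, expanding $\langle z,z\rangle$ gives
$$\Psi(z)-N=N\,\frac{1-\chi}{1+\chi}\,\big((1-X-Y)^2-2(1+\chi)XY\big).\tag{9}$$
The region between the arc and its two tangents is therefore
$$X,Y\ge0,\qquad\varphi_\chi(X,Y):=X+Y+\sqrt{2(1+\chi)XY}\le1.$$

Replace $h$ along the arc by the two tangents. They have rational slopes, so the resulting sums of integer parts are computed fast by the usual Euclidean algorithm for $\sum\lfloor(b-am)/q\rfloor$. For the hyperbola we must then add the number of lattice points with $X,Y>0$ and $\varphi_\chi\le1$. For the circle we must subtract the number with $X,Y\ge0$ and $\varphi_\chi<1$.

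The tangent directions $(q,-a)$ and $(q',-a')$ form a basis of $\mathbb Z^2$. So the lattice points in the relevant open or closed quadrant are
$$(X,Y)=\Big(\frac{i+\xi}A,\frac{j+\eta}B\Big),\qquad i,j\in\mathbb Z_{\ge0},$$
for computable $\xi,\eta\in[0,1]$ and $A,B>0$. Here
$$AB=|\det(p_0-o,p_1-o)|=\frac{|1-\chi|}{1+\chi}\,|\det(p_0,p_1)|\asymp N\epsilon^3.$$
If $A<1$ or $B<1$, only one row or column matters, and binary search gives the count fast. Assume that $A,B\ge1$.

### 5.3. Rounding

Round $A,B,\epsilon$ down to powers of two $A_0,B_0,\epsilon_0$. Choose a power of two $\delta$, depending only on $N$ and $\epsilon_0$, with
$$\delta\asymp\frac Q{N\epsilon^2},\qquad\delta A_0B_0\le\frac1{100}.$$
This is possible because $ABQ/(N\epsilon^2)\asymp Q\epsilon\le1$. By (8) we also have $\epsilon^2\ll\delta$.

Round $A$ down to a multiple $A'$ of $\delta A_0$. Choose a multiple $\xi'\in[0,1)$ of $\delta A_0$ with $|\xi-\xi'|\le\delta A_0$. Define $B'$ and $\eta'$ in the same way using $\delta B_0$. Put
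$$(X',Y')=\Big(\frac{i+\xi'}{A'},\frac{j+\eta'}{B'}\Big).$$
Then $|X-X'|\le\delta(1+X)$ and $|Y-Y'|\le\delta(1+Y)$. The *rounded count* is the number of $(i,j)$ with $\varphi_1(X',Y')\le1$. Its boundary is the fixed parabolic arc $\Gamma=\{\sqrt X+\sqrt Y=1\}$.

Suppose that $(i,j)$ contributes to exactly one of the true and rounded counts. Then $X,Y\le2$. The functions $\varphi_\chi$ and $\varphi_1$ are homogeneous of degree one, and $\varphi_\chi=(1+O(\epsilon^2))\varphi_1$ on the quadrant. Rescaling $(X,Y)$ therefore gives a point of the quadrant, within $O(\delta)$ of $(X',Y')$, at which $\varphi_1$ equals $\varphi_\chi(X,Y)$. On the segment from that point to $(X',Y')$, the function $\varphi_1$ takes the value $1$. Hence $(X',Y')$ is within $C_1\delta$ of $\Gamma$, for an absolute constant $C_1$.

### 5.4. The table and the corrections

For every $(A',B',\xi',\eta')$ we store the rounded count and a list of pairs $(i,j)$. The list contains every pair for which $(X',Y')$ is within $C_1\delta$ of $\Gamma$, and only pairs within $O(\delta)$ of $\Gamma$.

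Fix one of the $O(\log^3N)$ triples $(A_0,B_0,\epsilon_0)$ that occur, and one of the $\delta^{-2}$ pairs $(A',B')$. Put $r=1/(\delta A_0)$ and $s=1/(\delta B_0)$, which are integers. As $i,j,\xi',\eta'$ vary, $(X',Y')$ runs over the grid
$$\Big(\frac k{rA'},\frac l{sB'}\Big),\qquad k,l\in\mathbb Z_{\ge0}.$$
This grid has mesh $\asymp\delta$ in both directions. The pair $(\xi',\eta')$ corresponds to the class $(k\bmod r,\ l\bmod s)$.

Walking along $\Gamma$, we list the $O(1/\delta)$ grid points near it and sort them by class. This produces all the lists.

In each of $O(1/\delta)$ columns, the grid points with $\varphi_1\le1$ form an interval $0\le l<l_k$. The column adds $\lfloor l_k/s\rfloor$ to the count of every class with first coordinate $k\bmod r$, and a further $1$ to an initial segment of those classes. Record only the endpoints of these updates, and take prefix sums at the end.

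All $rs$ counts and lists are thus found in time $\tilde O(1/\delta+rs)=\tilde O(rs)$. Summing over $(A',B')$ and using (8), the cost up to logarithms is
$$\frac{rs}{\delta^2}=\frac1{\delta^4A_0B_0}\asymp\frac{N^3\epsilon^5}{Q^4}\le\frac{N^3}{Q^9}\le Q.$$

For each arc we now look up the rounded count, and correct it by testing each listed lattice point exactly. By §5.3 this gives the true count.

It remains to bound the number of tests. For a listed point $z$, the pair $(X,Y)$ is within $O(\delta)$ of $\Gamma$, and $(1-X-Y)^2=4XY$ on $\Gamma$. So (9) gives
$$|\Psi(z)-N|\ll N\epsilon^2(\delta+\epsilon^2)\ll Q,$$
and $z$ is close.

Apply the hyperbolic or Euclidean rotation that moves $p_0$ to $\phi=0$. Since $X,Y\ll1$, the image of $z$ is within $O(\epsilon\sqrt N)$ of the image of $p_0$. Hence the ray through $z$ meets the curve within $\phi$-distance $O(\epsilon)$ of the arc. The arcs do not overlap, so a given $z$ is tested for $O(1)$ arcs with each value of $\epsilon_0$. There are therefore $O(Q\log^2N)$ tests, and the total time is $\tilde O(Q)$. ∎

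## 6. Cusp forms: proof of Theorem 4

Constants may depend on $F$. Each of the forms $\Phi=F|_k\gamma$ satisfies $|\Phi(z)|\ll(\operatorname{Im}z)^{-k/2}$. Writing $\gamma$ in the standard generators by Euclid's algorithm identifies $F|_k\gamma$ among these finitely many forms.

At a point where $|z|$ and $1/\operatorname{Im}z$ are at most $e^{O(P)}$, we can evaluate $\Phi$ fast by moving $z$ to the standard fundamental domain and summing a Fourier series. Cauchy's formula then gives $P^{O(1)}$ Taylor coefficients fast.

Since $F$ may be replaced by $\overline{F(-\bar z)}$, it suffices to treat $\frac12-it$. Put $w=k/2-it$. Rotating the contour in Hecke's integral, as in [Vi], gives
$$\int_0^{e^{i/t}\infty}F(z)z^{w-1}dz=e^{i\pi w/2}(2\pi)^{-w}\Gamma(w)\,L(F,\tfrac12-it).\tag{10}$$
By Stirling's formula, the factor in front of $L$ has modulus $\asymp t^{(k-1)/2}$.

By the decay of $F$ at the cusps $0$ and $\infty$, the part of the integral with $\big|\log|z|\big|>3P$ is negligible. The integrand is $e^{O(P)}$ wherever $\arg z\asymp1/t$ and $\log|z|=O(P)$.

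If $P>t^{1/10}$, it is already fast to integrate Taylor expansions on $O(tP)$ pieces of the ray. So assume $P\le t^{1/10}$. Put $\ell=t^{1/3}$ and $Q=t^{2/3}$, and let $U$ be a power of two with $P\ell\le U<2P\ell$.

**Localization.** By Poisson summation, $P^{-1}\sum_{j\in\mathbb Z}g(Q\log z-j/P)$ differs negligibly from $1$ on the ray. It is therefore enough to compute the $O(P^2Q)$ integrals
$$I_x=\int F(z)z^{w-1}g\big(Q\log(z/x)\big)\,dz,\qquad x=e^{j/(PQ)},\quad|\log x|\le4P.$$

Take an interval $I\subseteq[x-x/Q,\,x+x/Q]$ with rational endpoints and length at least $x/Q$. Let $r=a/q\in I$ have the least denominator, and take $\bar a$ from Lemma 5. Choose $y\in[x/t,4x/t]$ so that $\lambda=q^2y$ is an integral power of two. Only $O(P)$ values of $\lambda$ occur.

Move the contour to the horizontal segment
$$z=r+y(u+i),\qquad-U\le u\le U.$$
On the rest of the ray and on the two vertical connecting segments, $\arg z\asymp1/t$ and $Q\big|\log|z/x|\big|\gg P$. Their contribution is negligible.

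Let $\gamma=\begin{pmatrix}a&b\\q&\bar a\end{pmatrix}\in SL_2(\mathbb Z)$, $\Phi=F|_k\gamma$ and $\beta=-\bar a/q$. Modularity and Lemma 5 give
$$F(z)=\big(-qy(u+i)\big)^{-k}\,\Phi\Big(\beta-\frac1{\lambda(u+i)}\Big),\qquad|\beta|\le\frac{2Q}{q^2x}\le\frac8{\lambda\ell}.\tag{11}$$

**Rounding.** Put $\omega=ty/r\in[\frac12,5]$, and round it down to $\omega_0\in(2\pi/U)\mathbb Z$. We have $z=r(1+\omega(u+i)/t)$, and $U^2/t\ll P^2$. Hence
$$z^{w-1}g\big(Q\log(z/x)\big)=r^{w-1}e^{-i\omega_0u}\,W(u/U),$$
where $W$ is holomorphic and of size $e^{O(P^2)}$ on the disc of radius $2$. Replace $W$ by a Taylor polynomial of degree $O(P^2)$.

Put $\delta=1/(8\lambda U^2)$, and round $\beta$ down to $\beta_0\in\delta\mathbb Z$. By (11), for each $\lambda$ there are $O(U^2/\ell)=O(P^2\ell)$ values of $\beta_0$. The argument of $\Phi$ in (11) has imaginary part at least $4\delta$. By Cauchy's estimate on a disc of radius $2\delta$, we need only $O(P^2)$ terms of the Taylor expansion in $\beta-\beta_0$.

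Up to a negligible error, $I_x$ is thus a fast computable linear combination of the numbers
$$\int_{-U}^U\Big(\frac uU\Big)^j(u+i)^{-k}\,\frac{\delta^m}{m!}\,\Phi^{(m)}\Big(\beta_0-\frac1{\lambda(u+i)}\Big)\,e^{-i\omega_0u}\,du,\qquad j,m\ll P^2.\tag{12}$$

**The table.** Fix $\Phi,\lambda,\beta_0,j,m$. There are $\ell P^{O(1)}$ choices. For complex $u$ within $\frac12$ of $[-U,U]$, the argument of $\Phi^{(m)}$ has imaginary part at least $2\delta$. So the factor multiplying $e^{-i\omega_0u}$ in (12) is holomorphic and of size $e^{O(P^2)}$ there.

On each interval $[n/4,(n+1)/4]$, replace this factor by its Taylor polynomial of degree $P^{O(1)}$ at $n/4$. Also expand $e^{-i\omega_0(u-n/4)}$ to $P^{O(1)}$ terms. Integrating the polynomials reduces (12) to $P^{O(1)}$ sums
$$\sum_{-4U\le n<4U}c_ne^{-i\omega_0n/4},$$
with $c_n$ independent of $\omega_0$. An FFT of length $4U$ evaluates such a sum for all $\omega_0$ at once.

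The table of all the numbers (12) therefore takes time $\ell^2P^{O(1)}$. The integrals $I_x$ then take time $QP^{O(1)}$ in total. Since $\ell^2=Q=t^{2/3}$, the theorem follows from (10). ∎

## References

[BI] E. Bombieri and H. Iwaniec, *On the order of $\zeta(\frac12+it)$*, Ann. Scuola Norm. Sup. Pisa (4) 13 (1986), 449–472.

[H1] G. A. Hiary, *Fast methods to compute the Riemann zeta function*, Ann. of Math. 174 (2011), 891–946.

[H2] G. A. Hiary, *A nearly-optimal method to compute the truncated theta function, its derivatives, and integrals*, Ann. of Math. 174 (2011), 859–889.

[H3] G. A. Hiary, *Asymptotics and formulas for cubic exponential sums*, arXiv:1707.03448.

[Hu] M. N. Huxley, *Area, Lattice Points, and Exponential Sums*, Oxford University Press, 1996.

[J] M. Jutila, *Lectures on a Method in the Theory of Exponential Sums*, Tata Institute, 1987.

[K] A. Kuznetsov, *Computing the truncated theta function via Mordell integral*, arXiv:1306.4081.

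[LB] D. M. Lewis and A. R. Brereton, *A computational algorithm for the Hardy function $Z(t)$, utilising sub-sequences of generalised cubic Gauss sums*, arXiv:2607.15310.

[Li] D. Li, *Computing the divisor summatory function in $N^{9/28+o(1)}$*, arXiv:2609.29949.

[OS] A. M. Odlyzko and A. Schönhage, *Fast algorithms for multiple evaluations of the Riemann zeta function*, Trans. Amer. Math. Soc. 309 (1988), 797–809.

[Po] D. H. J. Polymath (T. Tao, E. Croot and H. Helfgott), *Deterministic methods to find primes*, Math. Comp. 81 (2012), 1233–1246.

[Sc] A. Schönhage, *Numerik analytischer Funktionen und Komplexität*, Jahresber. Deutsch. Math.-Verein. 92 (1990), 1–20.

[Sh] P. Shiu, *A Brun–Titchmarsh theorem for multiplicative functions*, J. Reine Angew. Math. 313 (1980), 161–170.

[Sl] R. Sladkey, *A successive approximation algorithm for computing the divisor summatory function*, arXiv:1206.3369.

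[Vi] P. Vishe, *Rapid computation of $L$-functions for modular forms*, arXiv:1108.4887.
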